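\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bA}{\mathbf A}
\newcommand{\bT}{\mathbf T}
\newcommand{\bv}{\mathbf v}
\newcommand{\bm}{\mathbf m}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Dickson's conjecture for totients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any number of pairwise non-proportional linear forms are
simultaneously of the shape $\phi(pq)$, with primes $p>q>3$, infinitely
often, unless a congruence modulo $12$ prevents it. One more form can be
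made prime at the same time, and others can be made nontotients. It follows
that every finite pattern in the classes $0,4,8,12,16$ modulo $24$ occurs
infinitely often as a block of consecutive totients, and that the totients
have upper Banach density at least $5/24$. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cV$ denote the set of values of Euler's function $\phi$, whose
elements are called totients. We ask which finite patterns recur infinitely
often in $\cV$.

Ford and Konyagin \cite{FK} studied patterns with two elements, that is, the
set $\cD$ of positive integers having infinitely many representations as a
difference of two totients. From the theory of bounded gaps between primes
they deduced that $\min\cD\le154$ and that $\cD$ contains all multiples of an
explicit integer. They also showed that the Generalized Elliott--Halberstam
Conjecture would put every even number in $\cD$. For longer patterns,
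Deshouillers, Eyyunni and Gun \cite{DEG} assumed Dickson's prime $k$-tuples
conjecture and found arbitrarily long progressions of difference $4$ in
$\cV$. They asked for an unconditional proof that $\cV$ has positive upper
Banach density.

We show that the analogue of Dickson's conjecture holds for the totients
$\phi(pq)$, even with one prime added to the tuple.

\begin{thm}\label{main}
Let $1\le k\le k'$, and let $f_i(n)=b_in+c_i$, $0\le i\le k'$, be pairwise
non-proportional linear forms with integer coefficients and $b_i\ge1$.
Suppose that $(b_0,c_0)=1$, that no $f_j$ with $j>k$ is proportional to
$f_0-1$, and that for some integer $n_0$,
\begin{equation}\label{local}
(f_0(n_0),6)=1,\qquad f_i(n_0)\equiv0\text{ or }4\pmod{12}\quad(1\le i\le k).
\end{equation}
Then there are infinitely many $n$ for which
\begin{enumerate}
\item[(a)] $f_0(n)$ is prime;
\item[(b)] $f_i(n)=\phi(p_iq_i)$ with primes $p_i>q_i>3$, for $1\le i\le k$;
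\item[(c)] $f_j(n)\notin\cV$ for $k<j\le k'$.
\end{enumerate}
In fact, for an unbounded set of $x$, there are at least
$x\exp(-(\log\log x)^5)$ such $n$ in $[x,2x]$.
\end{thm}

Condition \eqref{local} is necessary, since $(p-1)(q-1)\equiv0$ or
$4\pmod{12}$ for all primes $p,q>3$. If no prime is wanted, one may take
$f_0(n)=6n+c$ for a suitable $c$.

\medskip
\textbf{Definition.} An integer is \emph{free} if it is congruent to
$0,4,8,12$ or $16$ modulo $24$.
\medskip

At the free positions of an interval, membership of $\cV$ can be prescribed
arbitrarily.

\begin{thm}\label{pattern}
Let $\cH\subset[-C,C]$ be a set of even integers, all of them free with at
most one exception $h_0$, and suppose that $h_0\not\equiv2\pmod{12}$. Then for
infinitely many $n$,
\[
\cV\cap[24n-C,\,24n+C]=24n+\cH .
\]
\end{thm}

\begin{thm}\label{gaps}
\begin{enumerate}
\item[(i)] A finite sequence of positive integers occurs infinitely often as
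a sequence of successive gaps between totients if all its terms are divisible
by $8$, or all are divisible by $12$, or all are divisible by $4$ and there are
at most ten of them.
\item[(ii)] Every positive even integer lies in $\cD$.
\item[(iii)] The upper Banach density of $\cV$ is at least $5/24$.
\end{enumerate}
\end{thm}

By comparison, the upper Banach density is at most $1/4$, because totient-free
residue classes cover almost all integers $\equiv2\pmod4$ \cite{FKP}. We do
not close this gap. The classes that are not free are discussed in the Remarks
at the end of Section \ref{sec:main}.

To prove Theorem \ref{main} we force each $f_i(n)$ to have many divisors $m$,
and look for one with $m+1$ and $f_i(n)/m+1$ both prime. Seeking shifted primes
among the divisors of a highly composite number is an idea of Prachar
\cite{Prachar}. We show that the number of successful $m$ is almost always
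close to a sieve prediction. The variance factors over two long variables, and
this allows the large sieve to remove the conditions imposed by the other
forms, however many there are.

The variance estimate needs information on primes $dt+1$ with $d$ very small
compared with $t$ (Lemma \ref{primes}). Here we use the determinant method of
OpenAI \cite{OAI1,OAI2}. The determinant equation, its lifting by a common
smooth factor, the division into major and minor arcs, and the model of
divisibility by random lines modulo $p$ all come from \cite{OAI2}. An estimate
of the same kind as Lemma \ref{primes} is obtained by that method in \cite{TP}.
We need arbitrary coefficients on $d$, a growing number of prime factors, and
a saving larger than every power of the logarithm, so we give a complete proof.
In it, the signed trace expansion of \cite{OAI2} is replaced by a bound for
random submatrices, in the spirit of \cite{RV}. The major arcs are treated by
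the method of Matom\"aki and Radziwi\l\l\ \cite{MR}. No result of
\cite{OAI1,OAI2,TP} is assumed.

\section{Proof of Theorems \ref{pattern} and \ref{gaps}}

\begin{proof}[Proof of Theorem \ref{pattern}]
By enlarging $C$ and adding elements outside the original interval, we may
assume that $\cH$ has a free element and an element $h_0$ that is not free.
We apply Theorem \ref{main}. For $f_1,\dots,f_k$ take the forms
\[
24n+h\quad(h\in\cH,\ h\equiv0,4\bmod12),\qquad
12n+h/2\quad(h\in\cH,\ h\equiv8\bmod24),
\]
noting that $2\phi(pq)=\phi(3pq)$. If $h_0\equiv6,10\pmod{12}$, let
$f_0(n)=24n+h_0+1$. If $h_0\equiv20\pmod{24}$, let $f_0(n)=12n+h_0/2+1$. When
$f_0(n)$ is a large prime, $24n+h_0$ equals $\phi(f_0(n))$ or $\phi(3f_0(n))$
respectively. For the remaining forms take $24n+h$ with $h$ even, $|h|\le C$
and $h\notin\cH$.

All the hypotheses hold, with one exception: when $h_0\equiv20\pmod{24}$, the
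last list may contain $24n+h_0+2=2f_0(n)$. In that case we omit this form and
confine $n$ to the class modulo $5$ in which $f_0(n)\equiv2\pmod5$. For a
prime $p>3$, the number $2p$ is a totient only if $2p+1$ is prime, so
$2f_0(n)\notin\cV$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaps}]
(i) Let $\cH$ consist of the partial sums of the sequence, including $0$. In
the first two cases they are all free. In the third they are at most eleven
numbers in six classes modulo $24$, so after translation by a multiple of $4$
at most one is $\equiv20\pmod{24}$.

(ii) For even $d$ take $\cH=\{4,d+4\}$ if $d\equiv2\pmod{12}$, and
$\cH=\{0,d\}$ otherwise.

(iii) Let $\cH$ be the set of all free integers in $[-C,C]$, and let
$C\to\infty$.
\end{proof}

\section{Notation and standard estimates}

From now on $x$ is large, and
\begin{gather*}
L=\log x,\quad K=\lfloor\log L\rfloor,\quad r=K^2,\quad y=L^{0.01},\quad
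H=y^{Kr},\quad \Pi=\prod_{p\le2y}p,\\
\Delta=\exp(L^{0.02}),\qquad D=\exp(L^{0.03}),\qquad z=\exp(L^{1/2}).
\end{gather*}
We shall constantly use the relations
\[
L^rK^{Kr}=H^{o(1)},\qquad H\Pi=\Delta^{o(1)},\qquad \Delta=D^{o(1)},\qquad
(2D)^r\le\exp(L^{0.04}).
\]
We write $n\sim N$ for $N<n\le2N$, and $e(\theta)=e^{2\pi i\theta}$. The divisor
functions are $\tau$ and $\tau_4$. An integer is \emph{rough} if it has no
prime factor $\le z$. Put
\[
\nu(n)=1_{n\text{ rough}}\prod_{p\le z}(1-1/p)^{-1},\qquad h=\Lambda-\nu .
\]

Call $x$ \emph{good} if no Dirichlet $L$-function of modulus at most
$\exp(L^{1/4})$ has a real zero exceeding $1-L^{-1/2}$. There are arbitrarily
large good $x$. Indeed, by the Landau--Page theorem, if $x$ is large and neither
$x$ nor $2x$ is good, then the same zero is responsible for both. If no large
$x$ were good, one zero would be responsible for all $2^jx$, which is
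impossible. \emph{We assume throughout that $x$ is good.}

\begin{lem}\label{standard}
Fix $\delta>0$ and let $x^\delta\le Y\le x^3$.
\begin{enumerate}
\item[(i)] Let $E(Y,q)$ be the maximum of
$\big|\sum_{n\le t,\,n\equiv b\,(q)}\Lambda(n)-t/\phi(q)\big|$ over $t\le Y$ and
$(b,q)=1$. Then $\sum_{q\le Y^{1/3}}E(Y,q)\ll Y\exp(-L^{1/5})$. The same holds
with $\nu$ in place of $\Lambda$.
\item[(ii)] For $q\le\exp(L^{1/4})$, $|t|\le x^6$ and every $b$,
\[
\sum_{n\le Y,\ n\equiv b\,(q)}\mu(n)n^{it}\ll Y\exp(-L^{1/5}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $\Lambda$, follow the proof of the Bombieri--Vinogradov theorem in
\cite[Ch.~28]{Dav}. Conductors above $\exp(L^{1/4})$ contribute
$\ll YL^{O(1)}\exp(-L^{1/4})$. Since $x$ is good, the prime number theorem for
each character of smaller conductor has error $O(Y\exp(-c\sqrt L))$
\cite[Ch.~20]{Dav}. For $\nu$, the fundamental lemma of the sieve
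\cite[Lemma 6.3]{IK}, with level $Y^{1/3}$, gives the main term
$(t/q)\prod_{p\mid q,\,p\le z}(1-1/p)^{-1}$ with error
$O((Y/q)\exp(-c\sqrt L))$. This main term is $(1+O(L/z))t/\phi(q)$.

For (ii), remove the factor $(b,q)$ from $n$ and expand in characters modulo
$q$. By the Vinogradov--Korobov region \cite[Ch.~9]{Mont} and the goodness of
$x$, their $L$-functions have no zeros in $\Re s\ge1-3L^{-0.7}$,
$|\Im s|\le x^7$. Their reciprocals are then $\ll L^{O(1)}$ for
$\Re s\ge1-L^{-0.7}$, $|\Im s|\le 2x^6$. Apply Perron's formula, truncated at
height $\exp(L^{1/4})$.
\end{proof}

We also use the upper bound sieve \cite[Theorem 2.2]{HR} in the following form.
Take a bounded number of pairwise non-proportional integer linear forms with
coefficients $x^{O(1)}$, and numbers $2\le z_i\le x^{1/4}$. In an interval of
length $S\ge x^{1/10}$, the number of integers at which, for every $i$, the
$i$th form has no prime factor $\le z_i$ is
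\begin{equation}\label{sieve}
\ll S(\log L)^{O(1)}\prod_i(\log z_i)^{-1}.
\end{equation}

\section{A determinant equation}

The norm of a matrix means its operator norm.

\begin{lem}\label{random}
Let $\bA$ be a matrix with at most $n$ rows and at most $n$ columns, and let
$\cP_1,\dots,\cP_m$ be disjoint sets. At each level $l\le m$, suppose that either
the rows or the columns are partitioned into cells labelled $(p,\ell)$ with
$p\in\cP_l$. Let the $\ell_p$ be independent random variables with
$\PP(\ell_p=\ell)\le1/D$ for every cell $(p,\ell)$, and form $\bT$ from $\bA$ by
keeping only the cells $(p,\ell_p)$ at every level. Let $\kappa_i$ be the largest
norm of a submatrix formed by choosing $i$ levels and keeping a single cell at
each of them. Then, outside an event of probability at most $m(n+1)^m2^{-L}$,
\[
\|\bT\|^2\le L^m\max_{0\le i\le m}D^{i-m}\kappa_i^2 .
\]
\end{lem}

\begin{proof}
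The matrix Chernoff inequality \cite[Theorem 1.1]{Tropp} implies the following.
If $X_p$ are independent positive semidefinite matrices of size at most $n$ and
norm at most $R$, and $t\ge6\|\EE\sum X_p\|$, then
$\PP(\|\sum X_p\|\ge t)\le n2^{-t/R}$.

Let $A$ be a fixed submatrix of $\bA$, and consider a level that partitions the
rows into blocks $A_{p,\ell}$. (For columns, take adjoints.) Random restriction
at this level gives a matrix $A'$ with
$A'^*A'=\sum_pA_{p,\ell_p}^*A_{p,\ell_p}$, whose mean is at most $A^*A/D$ in the
semidefinite order. Hence, with probability at least $1-n2^{-L}$,
\[
\|A'\|^2\le L\max\Big(\|A\|^2/D,\ \max_{p,\ell}\|A_{p,\ell}\|^2\Big).
\]
At level $l$, apply this, conditionally on the earlier levels, to every $A$
formed by random restriction at the levels below $l$ and by keeping either
everything or one cell at each level above $l$. There are at most $(n+1)^{m-1}$
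such $A$. Combining the inequalities for $l=m,m-1,\dots,1$ proves the lemma.
\end{proof}

\begin{lem}\label{det}
Fix $\delta>0$. Let $1\le\rho\le r$, and let $\cP_1,\dots,\cP_{2\rho}$ be
disjoint sets of primes in $(D,2D]$. Suppose that $1\le B\le H^2$,
$U\ge W\ge x^\delta$ and $X=UW\le x^3$. Put
\[
S=\sum_{aP(uw'-1)=a'P'(u'w-1)}
\alpha(aP)\alpha'(a'P')\beta(u)\gamma(w')\beta'(u')\gamma'(w).
\]
Here $u,u'\sim U$ and $w,w'\sim W$; the numbers $a,a'\sim B$ are coprime divisors
of $\Pi$; $P\sim N$ is a product of one prime from each of
$\cP_1,\dots,\cP_\rho$; and $P'\sim N$ is a product of one prime from each of
$\cP_{\rho+1},\dots,\cP_{2\rho}$. Assume that all six coefficients are bounded by
$1$, and that one of $\beta,\gamma$ is the restriction of $\mu\chi$ to an
interval, for a character $\chi$ of modulus at most $H$. Then
\[
|S|\le H^{o(1)}B^{1/2}NX .
\]
\end{lem}

The trivial bound is $BNXL^{O(1)}$.

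\begin{proof}
We may assume that $D^\rho/2\le N\le(2D)^\rho$. Put
\[
n=aPuw',\qquad n'=a'P'u'w,\qquad j=n-n'-aP+a'P',
\]
so that the equation reads $j=0$. It implies $|X\log(n/n')|\le3$. It also
implies $P\mid u'w-1$ and $P'\mid uw'-1$, whence
\begin{equation}\label{coprime}
(P,w)=(P',w')=1 .
\end{equation}
Let $\psi=1_{(0,1]}$ and $\psi'=1_{[-3,4]}$. We impose \eqref{coprime} and
replace the condition $j=0$ by the equivalent factor
\[
\int_{\mathbb R}\psi(X\log n-\eta)\psi'(X\log n'-\eta)\,d\eta
\cdot\int_0^1e(j\theta)\,d\theta .
\]
Let $\mathfrak M$ be the set of $\theta\in[0,1)$ with $\|q\theta\|\le\Delta/(BN)$
for some $1\le q\le\Delta$, and let $\mathfrak m$ be its complement. The measure
of $\mathfrak M$ is at most $2\Delta^2/N$. Accordingly
$S=S_{\mathfrak M}+S_{\mathfrak m}$.

\medskip
\emph{Step 1. The major arcs.}
We show that $S_{\mathfrak M}\ll NX$. The integral over $\eta$ is at most $1$,
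and vanishes unless $n-n'\ll BN$. Each $n\le16BNX$ has at most $\tau_4(n)$
representations. If \eqref{coprime} fails, then $n$ and $n'$ share a prime
$p\sim D$, so dropping \eqref{coprime} changes $S_{\mathfrak M}$ by
\[
\ll\frac{\Delta^2}{N}\cdot D\cdot\frac{BN}D\cdot\frac{BNX}DL^{15}\ll NX .
\]
For fixed $a,a',\theta$ the sum now has the form
$\int\Sigma(\eta)\Sigma'(\eta)\,d\eta$, where
\[
\Sigma(\eta)=\sum_{P,u,w'}\alpha(aP)e(-\theta aP)\beta(u)\gamma(w')e(\theta n)
\psi(X\log n-\eta).
\]
Trivially $\int|\Sigma'|^2\ll(BN)^2XL^{15}\ll\Delta^2N^2X$. It therefore suffices
to prove that $\int|\Sigma|^2\ll\Delta^{-12}N^2X$.

Write $\theta=b/q+\epsilon$ with $q\le\Delta$ and $|\epsilon|\le\Delta/(BN)$.
Split $P,u,w'$ into classes modulo $q$, and remove $e(\epsilon n)$ by partial
summation. This costs a factor $O(\Delta^4)$ in the $L^2$ norm, and replaces
$\psi$ by the indicator of a subinterval of $(0,1]$. By Plancherel's theorem,
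\[
\int|\Sigma|^2\ll\frac{\Delta^8}X\max\int_{\mathbb R}|A(t)F(t)G(t)|^2
\frac{dt}{1+(t/X)^2},
\]
the maximum being over the classes. Here $A(t)=\sum_Pc_PP^{it}$ with
$|c_P|\le1$, and $F,G$ are the Dirichlet polynomials of $\beta,\gamma$ restricted
to classes modulo $q$, named so that $F$ contains $\mu\chi$. Let $Y\in\{U,W\}$ be
the length of $G$. The mean value theorem \cite[Theorem 9.1]{IK} gives
$\int_I|FG|^2\ll X^2L^3$ for every interval $I$ of length $X$. This disposes of
$|t|>X^2$ and of the $t$ with $|A(t)|\le N\Delta^{-11}$. It remains to prove
\begin{equation}\label{large}
\int_{\cT}|FG|^2\ll\Delta^{-20}X^2,\qquad
\cT=\{t\in I:|A(t)|>N\Delta^{-11}\},
\end{equation}
for such intervals $I\subset[-X^2,X^2]$.

Let $k\ll L^{0.97}$ be the least integer with $N^k\ge X$. The coefficients of
$A^k$ are at most $k!^\rho$ in size, and their absolute values sum to at most
$(2N)^k$. Thus $\int_I|A|^{2k}\ll(2N)^{2k}k!^\rho$, and $\cT$ has measure
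$\ll(2\Delta^{11})^{2k}k^{k\rho}=x^{o(1)}$. Van der Corput's estimates
\cite[Ch.~8]{IK} give $\sum_{m\sim Y}m^{it}\ll Y/(1+|t|)+Y^{1-c}$ for $|t|\le X$,
with $c=c(\delta)>0$. By duality,
\[
\int_\cT|G|^2\ll Y\sup_{t\in\cT}\int_\cT\Big|\sum_{m\sim Y}m^{i(t-t')}\Big|\,dt'
\ll Y^2L .
\]
Lemma \ref{standard}(ii) gives $F(t)\ll H(X/Y)\exp(-L^{1/5})$, and \eqref{large}
follows.

\medskip
\emph{Step 2. Passage to lattice points.}
In $S_{\mathfrak m}$ we average over the $\tau(\Pi)/\tau(aa')$ divisors $g$ of
$\Pi/(aa')$, and put
\[
s=ag,\qquad s'=a'g,\qquad \xi=(sPu,w),\qquad \xi'=(s'P'u',w').
\]
The divisors $s,s'$ of $\Pi$ determine $g=(s,s')$, $a$ and $a'$. Moreover
\[
j=\frac{\det(\xi,\xi')-sP+s'P'}{g},\qquad
\frac n{n'}=\frac{\xi_1/\xi_2}{\xi_1'/\xi_2'}.
\]
Translating $\eta$, we obtain
$S_{\mathfrak m}=\tau(\Pi)^{-1}\int S(\eta)\,d\eta$, where $S(\eta)$ is the
bilinear form with kernel
\begin{equation}\label{kernel}
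1_{a,a'\sim B}\,\tau(aa')\,\alpha(aP)\alpha'(a'P')\int_{\mathfrak m}e(j\theta)\,d\theta
\end{equation}
evaluated at the vectors
\begin{align*}
f_\eta(\xi,s,P)&=\beta(u)\gamma'(w)\psi(X\log(\xi_1/\xi_2)-\eta),\\
f'_\eta(\xi',s',P')&=\beta'(u')\gamma(w')\psi'(X\log(\xi_1'/\xi_2')-\eta).
\end{align*}
These are supported on the triples just described that satisfy \eqref{coprime}.
Note that $\tau(aa')=H^{o(1)}$ and
\begin{equation}\label{vectors}
\int\big(\|f_\eta\|^2+\|f'_\eta\|^2\big)\,d\eta\ll\tau(\Pi)NX .
\end{equation}

Put $\zeta=e^{\eta/X}$, and let $\sigma$ be the power of $2$ with
$\sigma\le\zeta W/(NU)<2\sigma$. On the support of either vector we have
$\sigma/5\le s\le6\sigma$, and we need only consider
$NU/(3W)\le\zeta\le5\Pi NU/W$. The points $\xi,\xi'$ lie in the parallelogram
\[
\cC=\{\xi:\ |\xi_2|\le2W,\ |\xi_1-\zeta\xi_2|\le10\zeta/U\},
\]
whose area is $\asymp\sigma N$. Let $\lambda_1\le\lambda_2$ be its successive
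minima with respect to $\ZZ^2$. If $\lambda_2>1$, then every term of $S(\eta)$
has $n=n'$, hence $j\ne0$, and the integral in \eqref{kernel} is
$O(\Delta^2/N)$. These $\eta$ contribute
$\ll(\Delta^2/N)\sum_n\tau_4(n)^2\ll\Delta^3X$ to $S_{\mathfrak m}$. We assume
from now on that $\lambda_2\le1$.

Choose a basis $(m_1,w_1),(m_2,w_2)$ of $\ZZ^2$, of determinant $1$, attaining
the minima. Let $N_i$ be the power of $2$ in $[2/\lambda_i,4/\lambda_i)$. By
Minkowski's second theorem, $N_1N_2\asymp\sigma N$, and the coordinates
$\bv=(v_1,v_2)$ of any $\xi\in\cC$ in this basis satisfy $|v_i|\le N_i$. With
$\bm=(m_1,m_2)$ we have $\xi_1=\bm\cdot\bv$ and
$\det(\xi,\xi')=\det(\bv,\bv')$.

The \emph{type} of $\eta$ is $(\sigma,N_1,N_2,\bm\bmod\Pi)$. There are at most
$\Delta$ types. A type is \emph{regular} if $N_1\le N^{3/4}$. To each type we
attach a matrix $\bA$ with entries \eqref{kernel}. Its rows are the triples
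$(\bv,s,P)$ with
\[
|v_i|\le N_i,\quad s\mid\Pi,\quad \sigma/5\le s\le6\sigma,\quad
s\mid\bm\cdot\bv,\quad \bv\not\equiv0\ (\mathrm{mod}\ p)\ \text{ for all }p\mid P,
\]
and its columns $(\bv',s',P')$ are defined in the same way. Since $\bm$ is
primitive, $g\mid\det(\bv,\bv')$, so $j$ is an integer. There are at most $N^3$
rows and columns, and $\|\bA\|\le N^4$.

We have not required $P\mid\bm\cdot\bv$, so $\bA$ depends only on the type. Let
$\bT(\bm)$ be the submatrix on which $P\mid\bm\cdot\bv$ and
$P'\mid\bm\cdot\bv'$. Then
\begin{equation}\label{window}
|S(\eta)|\le\|\bT(\bm)\|\,\|f_\eta\|\,\|f_\eta'\| .
\end{equation}
This is the setting of Lemma \ref{random}, with $2\rho$ levels. At level
$l\le\rho$, the row $(\bv,s,P)$ lies in the cell $(p,\ell)$, where $p$ is the
factor of $P$ in $\cP_l$ and $\ell$ is the line spanned by $\bv$ in
$\mathbb F_p^2$. The other $\rho$ levels partition the columns in the same way.
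The matrix $\bT(\bm)$ is obtained by taking for $\ell_p$ the line
$\bm\cdot\bv\equiv0\pmod p$.

\medskip
\emph{Step 3. Norms of submatrices.}
We claim that, for $0\le i\le2\rho$,
\begin{equation}\label{kappa}
\kappa_i^2\le
\begin{cases}
H^{o(1)}BN^2D^{-i}&\text{for regular types},\\
\Delta^5N^2D^{-i}&\text{for all types}.
\end{cases}
\end{equation}

First take a regular type and $i=0$. By Parseval's identity in $P$ and in $P'$,
the block of $\bA$ with given $s,s'$ has norm at most $H^{o(1)}$ times the
supremum, over $\theta\in\mathfrak m$, of the norm of the matrix
$\big(e(\vartheta\det(\bv,\bv'))\big)$ on the box $|v_i|,|v_i'|\le N_i$, where
$\vartheta=\theta/g$. By Dirichlet's theorem there is a reduced fraction $b/q$
with $q\le gBN/\Delta$ and $|q\vartheta-b|\le\Delta/(gBN)$. As
$\theta\in\mathfrak m$, we have $q>\Delta$. The matrix is the tensor product of
$(e(\vartheta v_1v_2'))$ and its adjoint, so its norm is
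\[
\ll\sum_{|v|\le2N_1}\min(N_2,\|v\vartheta\|^{-1})
\ll(N_1/q+1)(N_2+qL)\le N\Delta^{-1+o(1)} .
\]
There are $\Delta^{o(1)}$ blocks, so $\kappa_0\le N$.

For the other cases write $\bA=\bA_1-\bA_2$, according to
$\int_{\mathfrak m}=1_{j=0}-\int_{\mathfrak M}$. Suppose that cells are
prescribed at $i_1$ row levels and $i_2$ column levels, with $i_1+i_2=i$.

The entries of $\bA_2$ are at most $\Delta^{2+o(1)}/N$. The number of surviving
rows is
\[
\ll\tau(\Pi)\cdot ND^{-i_1}\cdot N_1N_2\le\Delta^{o(1)}N^2D^{-i_1}.
\]
If $i_1\ge1$, then $\bv$ lies on a given line modulo a prime $p>D$, and $N_1N_2$
may be replaced by $N_1N_2/D+N_1$. For a regular type this gains a factor
$D^{-1/4}$. The same holds for the columns. Thus the Hilbert--Schmidt norm of the
submatrix of $\bA_2$ is small enough for \eqref{kappa}.

The nonzero entries of $\bA_1$ are at most $H^{o(1)}$, and satisfy
\begin{equation}\label{edge}
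\det(\bv,\bv')=sP-s'P' .
\end{equation}
We count them in a given row $(\bv,s,P)$. By \eqref{edge}, the vector $\bv'$
determines the column. A prescribed cell $(p,\ell)$ for the columns determines
$\bv'$ modulo $p$, because $\bv'\in\ell$ and
$\det(\bv,\bv')\equiv sP\not\equiv0\pmod p$. So the count is
\[
\ll(N_1D^{-i_2}+1)(N_2D^{-i_2}+1).
\]
This is always $\ll\Pi ND^{-i_2}$, and it is $\ll ND^{-i_2}$ if the type is
regular and $i_2\ge1$.

If the type is regular and $i_2=0$, fix one of the $O(B^2)$ possible values of
$s'=a'g$. For $p\mid s'$, the vector $\bv'$ lies on the line
$\bm\cdot\bv'\equiv0\pmod p$. For $p\mid a'$ it is moreover determined modulo
$p$ by \eqref{edge}, as before. Hence $\bv'$ lies in at most $g$ classes modulo
$s'$. Since $N_2\ge\Pi$, it has $\ll gN_1N_2/s'^2\ll N/B$ possible values. The row
therefore has $O(BN)$ nonzero entries.

Symmetric bounds hold in each column. The squared norm of a matrix is at most its
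largest absolute row sum times its largest absolute column sum, and this proves
\eqref{kappa}.

By Lemma \ref{random} and $N\le(2D)^\rho$, independent lines $\ell_p$ give
\begin{equation}\label{tail}
\PP(\|\bT\|>\Theta)\le2^{-L/2},
\end{equation}
where $\Theta=H^{o(1)}B^{1/2}\ge1$ for regular types and $\Theta=\Delta^3$
otherwise.

\medskip
\emph{Step 4. From random lines to the actual ones.}
Call $\eta$ \emph{exceptional} if $\|\bT(\bm)\|>2\Theta$. Both basis vectors lie
in $\cC$ and have determinant $1$, so $1\le20\zeta\max|w_i|/U$. It follows that
\begin{equation}\label{basis}
W/N^2\le\max|w_i|\le2W,\qquad U/40\le\max|m_i|\le N^2U .
\end{equation}
For the larger $|w_i|$ we have $m_i/w_i=\zeta(1+O(N^2/X))$. Thus a given basis
confines $\eta$ to an interval of length $O(N^2)$. We count the exceptional bases
of a given type by embedding $\bm$ in one of two families.

If $U/W\ge\exp(L^{1/2})$, fix $(w_1,w_2)$ in one of $O(W^2)$ ways. Then
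$\bm=\bm_0+t(w_1,w_2)$, where $t$ lies in a fixed class modulo $\Pi$ and in an
interval of length $2N^4U/W$. Let $t$ range over all such integers, and put
$k=\lfloor L^{1/4}\rfloor$.

If $U/W<\exp(L^{1/2})$, let $\bm$ range over all points of $[-N^2U,N^2U]^2$ in its
class modulo $\Pi$, and put $k=\lfloor L^{3/4}\rfloor$. When $p$ divides both
coordinates of $\bm$, we keep no cell $(p,\ell)$. By \eqref{basis} and $U\ge W$,
each $\bm$ belongs to $O(1)$ bases.

In either family, if the parameter is uniform modulo a product of primes
$p\sim D$, then the corresponding $\ell_p$ are independent and each line has
probability at most $1/p$. Now $\operatorname{tr}(\bT\bT^*)^k$ is a sum of
$N^{O(k)}$ terms of size $N^{O(k)}$. Each is periodic in the parameter, with a
period at most $(2N)^{2k}$ that is coprime to $\Pi$. So the average of the trace
over the family differs from its expectation for independent lines by at most
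$N^{O(k)}W/U$ in the first case and $N^{O(k)}/U$ in the second. Both are $o(1)$,
since $\log N\le L^{0.04}$. By \eqref{tail} the expectation is at most
\[
N^3\big(\Theta^{2k}+N^{8k}2^{-L/2}\big)\ll N^3\Theta^{2k}.
\]
Hence $\|\bT\|>2\Theta$ for a proportion $O(N^34^{-k})$ of the family. The number
of exceptional bases is $\ll N^{O(1)}4^{-k}X$ in the first case, and
$\ll N^{O(1)}4^{-k}XU/W$ in the second. In both cases the exceptional $\eta$ have
measure $O(XN^{-10})$. Since $|S(\eta)|\le N^7$, they contribute $O(X)$.

\medskip
\emph{Step 5. Conclusion.}
By \eqref{vectors} and \eqref{window}, the non-exceptional $\eta$ of regular type
contribute at most $H^{o(1)}B^{1/2}NX$ to $S_{\mathfrak m}$.

If the type is not regular, then $\lambda_1<4N^{-3/4}$. So
$\|\zeta w\|\ll\Pi N^{1/4}/W$ for some $1\le w\le8WN^{-3/4}$. Such $\zeta$ occupy
measure $O(\Pi N^{-1/2})$ in each unit interval. As $d\eta=X\,d\zeta/\zeta$, the
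corresponding $\eta$ have measure at most $\Delta^{o(1)}XN^{-1/2}$. There are
$O(\Pi N)$ lattice points in $\cC$, and each is accompanied by at most $\tau(\Pi)$
values of $s$ and $L^\rho$ values of $P$ in the support of $f_\eta$. Thus
$\|f_\eta\|^2\le\Delta^{o(1)}N$, and likewise for $f'_\eta$. The non-exceptional
$\eta$ of these types contribute $\ll\Delta^4N^{1/2}X\ll NX$.
\end{proof}

\section{Primes of the form $dt+1$}

\begin{lem}\label{primes}
Fix $\delta>0$ and let $x^\delta\le T\le x^2$. Let $1\le\rho\le r$, and let
$\cP_1,\dots,\cP_\rho$ be disjoint sets of primes in $(D,2D]$. Suppose that
$|\alpha(d)|\le1$, and that $\alpha$ is supported on numbers $d=aP$, where
$a\mid\Pi$, $H^{1/8}\le a\le H^2$, and $P$ is a product of one prime from each
$\cP_l$. Then
\[
\sum_{t\le T}\Big|\sum_d\frac{\alpha(d)}d\,h(dt+1)\Big|^2\ll TH^{-1/40}.
\]
\end{lem}

\begin{proof}
After a dyadic decomposition we may assume that $a\sim B$ and $P\sim N$, with
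$H^{1/8}/2\le B\le H^2$. For an arithmetic function $F$ put
\[
\|F\|^2=\sum_{t\le T}\Big|\sum_d\alpha(d)F(dt+1)\Big|^2,
\]
and let $[F,F']$ be the associated inner product. It suffices to prove, for every
such $\alpha$, that $\|h\|^2\le H^{o(1)}B^{7/4}N^2T$.

Put $Y=5BNT$ and $Z=T^{1/8}$. Upper bound sieve weights of level $T^{1/4}$ give,
by the fundamental lemma, a divisor sum $\nu^+\ge\nu$ with
$\sum_{n\le Y}(\nu^+-\nu)(n)\ll Y\exp(-L^{1/5})$. By Vaughan's identity
$h=h_1+h_2+h_3$, where
\begin{gather*}
h_1=\mu_{\le Z}*\log-\mu_{\le Z}*\Lambda_{\le Z}*1-\nu^+,\\
h_2=\mu_{>Z}*(\Lambda_{>Z}*1),\qquad h_3=\Lambda_{\le Z}+\nu^+-\nu .
\end{gather*}
Since $BN\le\exp(L^{0.05})$, a trivial estimate gives $[h_3,h]\ll T$.

We have $h_1(n)=\sum_{q\mid n,\,q\le T^{1/4}}(c_q+c_q'\log n)$ with
$c_q,c_q'\ll L$. The terms $d=d'$ in $[h_1,h]$ contribute $O(BNTL^4)$. For
$d\ne d'$, the condition $q\mid dt+1$ is either insoluble or places $d't+1$ in one
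class $b$ modulo $qd'$, and then $(b,qd')$ divides $d-d'$. If $(b,qd')>1$, the
elements of this class share a prime factor below $z$, and the sum of $|h|$ over
it is $O(L)$. For the reduced classes we use Lemma \ref{standard}(i) and partial
summation. Thus $[h_1,h]\ll BNTL^4$. By Cauchy's inequality,
\[
\|h\|^2\le\|h_2\|^2+O(BNTL^4).
\]

On $[1,Y]$ the function $h_2$ is a linear combination, with coefficients $O(L)$,
of $O(L^2)$ functions $G=\beta*\gamma$. Here $\beta,\gamma$ are as in
Lemma \ref{det}, with $U\ge W\ge Z/2$ and $X=UW\le Y$. By positivity we may extend
the sum in $\|G\|^2$ to all $t\ge1$, which gives
\[
\|G\|^2\le\sum_{d,d'}\alpha(d)\overline{\alpha(d')}\sum_{t\ge1}G(dt+1)G(d't+1).
\]
The inner sum is $O(TL^3)$, by Cauchy's inequality and Shiu's bound \cite{Shiu}
for $\tau^2$ in progressions. Write $d=aP$, $d'=a'P'$ and $g=(a,a')$. There are
$\ll B^2N^2/D+B^{3/2}N^2$ pairs with $(P,P')>1$ or $g>B^{1/2}$, and their
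contribution is acceptable.

For the other pairs, fix $g$. The pairs $(M,M')=(d't+1,dt+1)$ are exactly the
solutions in integers exceeding $1$ of
\[
(a/g)P(M-1)=(a'/g)P'(M'-1),\qquad M\equiv1\pmod g .
\]
We detect the congruence by an average over the characters modulo $g$, which twist
$\beta$ and $\gamma$. Next, split each $\cP_l$ at random into a left and a right
part. A coprime pair $P,P'$ has all factors of $P$ on the left and all factors of
$P'$ on the right with probability $4^{-\rho}$. Our sum is therefore $4^\rho$ times
an average of sums $S$ as in Lemma \ref{det}, with $B/g$ in place of $B$. The total
is at most
\[
H^{o(1)}\sum_{g\le B^{1/2}}(B/g)^{1/2}NX\le H^{o(1)}B^{7/4}N^2T .\qedhere
\]
\end{proof}

\section{Totients at linear forms: proof of Theorem \ref{main}}\label{sec:main}

Implied constants may now depend on the forms. Let $C_0$ be a constant exceeding
$2k'+3$, every $b_i$, and every $|b_ic_j-b_jc_i|$. By the Chinese Remainder Theorem
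we may assume that $f_0(n_0)$ has no prime factor $\le C_0$, and that all
$f_j(n_0)$ are positive. For $j>k$, let $e_j$ be the largest divisor of $f_j(n_0)$
composed of primes $\le C_0$. Put
\[
Q_0=2\prod_{p\le C_0}p\,\prod_{j>k}e_j,\qquad Q_1=Q_0b_1\cdots b_k .
\]
If $n\equiv n_0\pmod{Q_0}$, then $f_j(n)/e_j$ is an integer coprime to $Q_0$. For
$1\le i\le k$ choose $u_i$ coprime to $Q_1$ with
\begin{equation}\label{ui}
2u_i\not\equiv-1,\ -f_i(n_0)\pmod p\qquad(3\le p\le C_0).
\end{equation}
This is clearly possible for $p\ge5$. For $p=3$, \eqref{local} allows
$2u_i\equiv1$.

Divide the primes $\equiv1\pmod{Q_1}$ in $(y,2y]$ into $kKr$ sets of nearly equal
size, and those in $(D,2D]$ into $kr$ such sets. Draw one prime from each set.
Group them, in a fixed way, into products $d_{i,l}$ ($1\le i\le k$, $1\le l\le r$),
each consisting of $K$ small primes and one large prime. With $V=x^{1/(10k)}$, draw
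also primes $v_i\sim2^iV$ with $v_i\equiv u_i\pmod{Q_1}$. All draws are uniform and
independent. Put
\[
M_i=v_i\prod_{l\le r}d_{i,l},\qquad M=M_1\cdots M_k .
\]
Then $M$ is squarefree and $M\le x^{1/9}$. By the prime number theorem modulo
$Q_1$, the product $g$ of any specified subfamily of the random primes satisfies
\begin{equation}\label{prob}
\PP(g=g_0)\le H^{o(1)}/g_0\qquad(g_0\ge1),
\end{equation}
and the possible values of $g$ lie within a factor $H^{o(1)}$ of each other.

Fix a nonzero smooth function $\Psi\ge0$ supported in $[1,2]$. For a function $G$ of
$n$ and the random primes, define
\[
\langle G\rangle=\EE\,\frac Mx
\sum_{\substack{n\equiv n_0\ (Q_0)\\ M_i\mid f_i(n)\ (1\le i\le k)}}\Psi(n/x)\,G .
\]
The sum runs over one class modulo $Q_0M$, so $\langle1\rangle\ll1$. For
$J\subseteq\{1,\dots,r\}$ let $m_{i,J}=2v_i\prod_{l\notin J}d_{i,l}$, which divides
$f_i(n)$. Put
\[
Z_i=2^{-r}\sum_J\Lambda\Big(\frac{f_i(n)}{m_{i,J}}+1\Big)\Lambda(m_{i,J}+1),
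\]
and define $Z_i^*$ in the same way with $\nu$ in place of $\Lambda$.

\begin{lem}\label{variance}
For $1\le i\le k$ and every fixed $A$, we have
$\langle(Z_i-Z_i^*)^2\rangle\ll L^{-A}$.
\end{lem}

\begin{proof}
Use the identity $\Lambda(a)\Lambda(b)-\nu(a)\nu(b)=h(a)\Lambda(b)+\nu(a)h(b)$, and
expand the square as an average over pairs $J,J'$. By Hoeffding's inequality, the
pairs with $|J\setminus J'|<r/8$ or $|J'\setminus J|<r/8$ contribute
$O(e^{-r/32}L^4)$, which is acceptable. Fix any other pair.

Let $d,d',g,g'$ be the products of the $d_{i,l}$ over $J\setminus J'$,
$J'\setminus J$, $J\cap J'$ and the complement of $J\cup J'$. Put $v=g'v_i$ and
write $f_i(n)=2dd'tv$, so that $g\mid t$. It suffices to show that
\[
\Sigma=\big\langle F_1(dt+1)F_2(d't+1)F_3(2d'v+1)F_4(2dv+1)\big\rangle\ll H^{-1/500}
\]
whenever $F_1,\dots,F_4\in\{\Lambda,\nu,h\}$ and either $F_1=h$ or $F_3=h$.

The variables $d,d',t,v$ are bounded by numbers $E,E',T_1,T_2$ with
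$EE'T_1T_2\le xH^{o(1)}$, $T_1\ge x^{1/2}$ and $T_2\ge V$. The number $2dd'tv$
equals $f_i(n)$ for some $n\equiv n_0\pmod{Q_0}$ precisely when
$2u_it\equiv f_i(n_0)\pmod{b_iQ_0}$, a condition on $t$ alone. The conditions
$M_j\mid f_j(n)$ for $j\ne i$ place $2dd'tv$ in a reduced class modulo $R=M/M_i$
that depends only on $R$. We detect this class by characters modulo $R$. By Fourier
inversion, $\Psi(n/x)$ is an integral of the functions $(2dd'tv)^{\mathrm i\xi}$
against a measure of bounded mass, so this weight factors too. Using \eqref{prob},
we obtain
\begin{equation}\label{factor}
|\Sigma|\le\frac{H^{o(1)}}x\sum_{R\le x^{1/9}}\frac1R\sum_{\chi\bmod R}
\Big|\sum_{d,d'}\omega(d)\omega'(d')\chi(dd')\,S_1(\chi)S_2(\chi)\Big|,
\end{equation}
where
\begin{align*}
S_1(\chi)&=\sum_{t\le T_1}\beta_1(t)\chi(t)F_1(dt+1)F_2(d't+1),\\
S_2(\chi)&=\sum_{v\le T_2}\beta_2(v)\chi(v)F_3(2d'v+1)F_4(2dv+1).
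\end{align*}
The coefficients are independent of $R$ and $\chi$. They satisfy
$|\omega|,|\omega'|,|\beta_2|\le1$ and $|\beta_1|\le\tau$, the last because of the
sum over $g\mid t$. The functions $\omega,\omega'$ are supported on the possible
values of $d,d'$, which have the shape required in Lemma \ref{primes}.

For each $R$, at most $H^{1/200}$ characters have conductor $\le H^{1/400}$.
Consider one of them. If $F_1=h$, fix $d'$ and $v$. All the factors other than
$h(dt+1)$ then depend on $d$ alone or on $t$ alone, so we may apply Cauchy's
inequality in $t$ and Lemma \ref{primes}. If $F_3=h$, fix $d$ and $t$, and argue in
the same way with $d'$ and $2v$. In both cases the expression inside the absolute
value in \eqref{factor} is at most $EE'T_1T_2H^{-1/80+o(1)}$ in size. These
characters contribute at most $H^{1/200-1/80+o(1)}$.

For the other characters, fix $d,d'$ and write $R=qq'$, where $q$ is the conductor.
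For fixed $q'$, the sums $S_1,S_2$ involve a primitive character modulo $q$, with
$t,v$ restricted to be coprime to $q'$. Cauchy's inequality and the large sieve
\cite[Theorem 7.13]{IK} give
\[
\sum_{q\sim Q}\frac1q\sideset{}{^*}\sum_{\chi\bmod q}|S_1S_2|
\ll\frac{L^{O(1)}}Q\big(Q+T_1^{1/2}\big)\big(Q+T_2^{1/2}\big)(T_1T_2)^{1/2}.
\]
For $H^{1/400}\le Q\le x^{1/9}$ this is $\ll T_1T_2H^{-1/400}L^{O(1)}$. Summing over
dyadic $Q$, over $q'$ with weight $1/q'$, and over $d,d'$, we get a contribution of
at most $H^{-1/400+o(1)}$.
\end{proof}

Define
\[
F(n)=1_{f_0(n)\text{ prime}}\,\log f_0(n)\prod_{j>k}\nu(f_j(n)/e_j)\,1_{f_j(n)\notin\cV}.
\]

\begin{lem}\label{lower}
We have $\langle FZ_1^*\cdots Z_k^*\rangle\gg L^{-k}$.
\end{lem}

\begin{proof}
It is enough to prove this bound for each choice of $J_1,\dots,J_k$. Write
$m_i=m_{i,J_i}$, and consider the $k'$ forms
\begin{equation}\label{forms}
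f_i(n)/m_i+1\quad(1\le i\le k),\qquad f_j(n)/e_j\quad(k<j\le k').
\end{equation}
By \eqref{local} and \eqref{ui}, neither these forms nor the numbers $m_i+1$ have a
prime factor $\le C_0$. Call an outcome of the draws \emph{admissible} if
\begin{enumerate}
\item[(i)] every $m_i+1$ is rough;
\item[(ii)] whenever $i\ne j$ are in $\{1,\dots,k\}$, $p\le z$, $p\mid M_j$ and
$p\mid f_j(n)$, we have $p\nmid f_i(n)+m_i$;
\item[(iii)] $f_0$ and the forms \eqref{forms} are pairwise non-proportional.
\end{enumerate}
Given the $d_{i,l}$, conditions (i) and (ii) exclude, for each $v_i$ separately, at
most two classes modulo each prime in $(C_0,z]$. By the fundamental lemma and
Lemma \ref{standard}(i), they hold with probability $\gg(\log z)^{-2k}=L^{-k}$.
Condition (iii) fails with probability $O(L/V)$. So an outcome is admissible with
probability $\gg L^{-k}$, and then every $\nu(m_i+1)\ge1$.

Fix an admissible outcome. Give each $n$ in our class modulo $Q_0M$ the weight
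$(M/x)\Psi(n/x)1_{f_0(n)\text{ prime}}\log f_0(n)$, multiplied by the values of $\nu$
at the forms \eqref{forms}. We bound the total weight from below by sifting these
forms. The values of $f_0(n)$ run over a reduced class modulo $b_0Q_0M$. A prime
$p\in(C_0,z]$ not dividing $M$ removes at most $k'$ of the $p-1$ available classes.
A prime $p\le z$ dividing $M_i$ can divide only the $i$th form, by (ii) and the
choice of $C_0$. It does so for a proportion $1/p$ of the $n$ if $p\mid m_i$, and
never otherwise. By the fundamental lemma with level $x^{1/9}$, the total weight is
at least
\[
c-O\Big(\frac{ML^{k'}}x\sum_{q\le x^{1/9}}\tau(q)^{k'}
\big(E(3b_0x,\,b_0Q_0Mq)+x^{1/2}\big)\Big)
\]
for a constant $c>0$. By \eqref{prob}, Cauchy's inequality, the trivial bound
$E(Y,q)\ll YL/q$ and Lemma \ref{standard}(i), the expectation of the error term is
$O(\exp(-L^{1/6}))$.

It remains to show, for each admissible outcome and each $j>k$, that the $n$ with
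$f_j(n)\in\cV$ have total weight $o(1)$. Suppose that $f_j(n)/e_j$ is rough and
$f_j(n)\in\cV$. A preimage of $f_j(n)$ must have a prime factor $p>z$, and so
\[
f_j(n)/e_j=ab,\qquad a>1,\qquad p=e'a+1
\]
for some $e'\mid e_j$. Both $a$ and $b$ are rough and coprime to $M$. We fix $e'$.
Fixing also one of $a,b$, of size $O(x^{1/2})$, confines $n$ to a progression to
which \eqref{sieve} applies.

If $a\le x^{1/2}$, fix $a$. By \eqref{sieve} the weight is $\ll(\log L)^{O(1)}/a$. By
the upper bound sieve again, the sum of $1/a$ over rough $a\in(z,x]$ with $e'a+1$
prime is $\ll(\log L)/\log z$. The total is at most $L^{-1/2+o(1)}$.

If $a>x^{1/2}$, fix $b$. Then $p=e'f_j(n)/(e_jb)+1$ is a new linear form in $n$,
taking a prime value. If it is not proportional to $f_0$ or to a form in
\eqref{forms}, the weight is $\ll(\log L)^{O(1)}/(bL)$, and
$\sum1/b\ll L/\log z$. The total is again at most $L^{-1/2+o(1)}$. Proportionality
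occurs for only $O(1)$ values of $b$. If the new form is proportional to one in
\eqref{forms}, we use it in place of that form in \eqref{sieve}, and find weight
$\ll(\log L)^{O(1)}(\log z)/L$. If it is proportional to $f_0$, then $b$ is bounded,
so the ratio of the two large primes $p$ and $f_0(n)$ lies in a fixed finite set.
The ratio must be $1$. Then $f_j$ is proportional to $f_0-1$, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The functions $F$, $Z_i$ and $Z_i^*$ are all $\ll L^{O(1)}$. By Lemma \ref{variance}
and Cauchy's inequality we may replace the $Z_i^*$ by the $Z_i$ in Lemma \ref{lower},
one at a time. Thus
\[
\langle FZ_1\cdots Z_k\rangle\gg L^{-k}.
\]
The number $m_{i,J}+1$ is a proper prime power with probability at most
$V^{-1/2+o(1)}$, and $f_i(n)/m_{i,J}+1$ is a proper prime power for $O(x^{1/2})$
values of $n$. These terms are negligible. In every other nonzero term,
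$p_i=f_i(n)/m_{i,J_i}+1$ and $q_i=m_{i,J_i}+1$ are primes with $p_i>q_i>3$, and $n$
satisfies (a), (b) and (c).

For a given $n$, there are $O(y^{Kr}L^r)$ possible values of $M_i$ dividing $f_i(n)$.
By \eqref{prob}, each $n$ therefore contributes at most $H^{k+o(1)}/x$. So at least
$xH^{-k-o(1)}$ integers $n\in[x,2x]$ satisfy (a), (b) and (c). Since
$\log H\le(\log\log x)^4$, the theorem follows.
\end{proof}

\textbf{Remarks.} The lower bound in Theorem \ref{main} holds for every large good
$x$, and hence for every large $x$ if there are no Landau--Siegel zeros.

A totient $\equiv2\pmod4$ has the form $\phi(p^a)$, and only $O(x^{1/2})$ of these up
to $x$ have $a\ge2$. A count like ours for a pattern with two elements
$\equiv2\pmod4$ would therefore give infinitely many pairs of primes with a prescribed
difference. In the class $2$ modulo $12$ one must have $a\ge2$, except for the totient
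$2$; see \cite{DP}.

The difference between $5/24$ and $1/4$ comes from the class $20$ modulo $24$. A
totient in this class either equals $2(p-1)$ with $p$ prime, or is divisible by
$q(q-1)$ for a prime $q\ge5$. These shapes do not supply the many trial divisors on
which Lemma \ref{variance} depends, and we cannot treat a prescribed pattern with two
elements in this class.

\end{document}
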